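\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cyl}{\mathscr{C}}
\newcommand{\dv}{\operatorname{div}_{\rho}}
\DeclareMathOperator{\tr}{tr}

\title[A monotone moment for cylindrical tangent flows]
{A monotone moment and the uniqueness of cylindrical tangent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colding--Minicozzi proved that a multiplicity one cylindrical tangent flow of a mean curvature flow is unique. We give a short proof of this theorem. Near a cylinder, a fourth moment of the Gaussian area measure decreases along the rescaled flow, and its rate of decrease bounds the speed at which the axis turns. The estimate behind this concerns a single time slice, and it also gives the rigidity of cylinders among shrinkers. No \L ojasiewicz inequality, comparison flow, or estimate on the size of the graphical region is needed.
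\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ is a mean curvature flow if its normal velocity equals its mean curvature vector $H$. Its tangent flows at the space-time point $(0,0)$ are the weak limits of the flows $\lambda_iM_{\lambda_i^{-2}t}$, $t<0$, as $\lambda_i\to\infty$. Such limits exist and shrink homothetically \cite{Hu,Il}. Since they are obtained by compactness, they might depend on the sequence $\lambda_i$.

For smooth models of multiplicity one, this dependence was ruled out by Schulze \cite{Sc} in the compact case, by Colding--Minicozzi \cite{CM} for cylinders, and by Chodosh--Schulze \cite{CS} in the asymptotically conical case. Colding--Ilmanen--Minicozzi \cite{CIM} had already shown that if one tangent flow is a cylinder then all of them are, so the issue in \cite{CM} is whether the axis can keep turning.

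There are now several proofs that it cannot. Those of Colding--Minicozzi \cite{CM,CM2} and Zhu \cite{Zh} go through \L ojasiewicz inequalities. Ghosh \cite{Gh}, adapting a method of Sz\'ekelyhidi, constructs comparison flows and proves a three-annulus lemma relative to them. Bamler--Lai \cite{BL} reduce the flow to a system of ordinary differential inequalities. These methods yield further information, such as rates or asymptotic expansions. However, each has to control the flow as a graph on balls whose radii grow at a definite rate. Our purpose is to prove the theorem without any such control.

\begin{thm}\label{main}
Let $1\le k\le n$ and $\Cyl=\mathbb S^k_{\sqrt{2k}}\times\R^{n-k}$. Suppose that one tangent flow at $(0,0)$ of a mean curvature flow $(M_t)_{t\in(-t_1,0)}$ in $\R^{n+1}$ is $\sqrt{-t}\,\Cyl$ with multiplicity one. Then every tangent flow at $(0,0)$ is $\sqrt{-t}\,\Cyl$ with multiplicity one.
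\end{thm}

As in \cite{Gh}, flows are smooth and properly immersed, with bounded area ratios. The Appendix removes the area bound, and also treats integral Brakke flows.

The proof follows two moments of the rescaled flow $M_\tau$,
\[
\int_{M_\tau}x\otimes x\;e^{-|x|^2/4}\,d\mathcal H^n
\qquad\text{and}\qquad
\int_{M_\tau}\big((|x|^2-2n)^2+\kappa\big)\,e^{-|x|^2/4}\,d\mathcal H^n ,
\]
where $\kappa$ is a large constant. The top $n-k$ eigenvectors of the first define an axis for $M_\tau$. Let $E$ be a weighted squared $H^1$ distance from $M_\tau$ to the cylinder with this axis, and let $\Phi$ be a weighted squared $L^2$ norm of the velocity. The axis turns with speed at most $C(E+\Phi)$. We show that the fourth moment, which is positive, decreases at a rate at least $c(E+\Phi)$. So the axis travels a finite distance. The monotonicity comes from the exact identity \eqref{key}, which takes the place of a second order expansion of the equation.

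To our knowledge, this monotone quantity and its use to control the axis are new. The other ingredients have precedents. The sign that we exploit is the second order obstruction of \cite{CM2,Zh}; it also governs the evolution of the quadratic mode in \cite{ADS,BL}. Rotating the cylinder to remove the rotational Jacobi fields is a familiar device \cite{BC,Zh,BL}. Lemma~\ref{nonconc} combines a Caccioppoli inequality in the style of Allard \cite{Al} with the Gaussian Poincar\'e inequality of \cite{Ec1} and \cite[Lemma~3.4]{CM}. Closest to it is the work of Fang--Han \cite{FH} on cylinders over minimal cones, where Gaussian tails are also controlled by first variation before blowing up to a Jacobi field.

Section~\ref{prelim} lists the standard facts that we assume and defines the axis. Section~\ref{sec:nonconc} proves a non-concentration estimate, and Section~\ref{sec:moments} proves the estimates for the two moments. In Section~\ref{sec:main} we deduce the rigidity of cylinders and Theorem~\ref{main}.

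\section{Preliminaries}\label{prelim}

A \emph{cylinder} is a rotation of $\Cyl$ about the origin, with multiplicity one. Constants $C$ depend only on $n$ unless stated otherwise. Matrices carry the Hilbert--Schmidt norm, and $a\otimes b=ab^{t}$.

Tangent flows need not be smooth, so we allow $M$ to be an integral $n$-varifold in $\R^{n+1}$, with area measure $\mu_M$ and generalized mean curvature vector $H$. Its unit normal $\nu$ is defined almost everywhere up to sign, and $H$ is parallel to $\nu$ \cite[5.8]{Br}. We write $D$ for the Euclidean gradient and $\nabla$ for its tangential part. \emph{All integrals over $M$ carry the Gaussian weight:} we put
\[
\rho=e^{-|x|^2/4},\qquad \int_Mg=\int g\,\rho\,d\mu_M,\qquad \phi=H+\tfrac12x^\perp .
\]
Fix a bound $\Lambda$ for the area ratios of the flow. We call $M$ \emph{admissible} if
\begin{equation}\label{area}
\mu_M(B_r(p))\le\Lambda r^n\qquad\text{for all }p\in\R^{n+1},\ r>0,
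\end{equation}
and $\int_M(1+|x|)^j|\phi|^2<\infty$ for every $j$. A \emph{shrinker} is an admissible $M$ with $\phi=0$. By \eqref{area}, the integral of a fixed polynomial over $M\setminus B_R$ tends to zero as $R\to\infty$, uniformly in $M$. Hence integrals of polynomials are continuous under weak convergence of measures.

For a vector field $X$, let $\dv X=\operatorname{div}_MX-\frac12x\cdot X$. Note that
\[
\dv(gX)=g\dv X+\nabla g\cdot X .
\]
If $M$ is admissible and $X$, $DX$ grow at most polynomially, the first variation formula for $\rho X$ reads
\begin{equation}\label{fv}
\int_M\dv X=-\int_M\phi\cdot X .
\end{equation}

From now on $M_\tau$ denotes the rescaled flow $(-t)^{-1/2}M_t$, where $\tau=-\log(-t)$. It satisfies \eqref{area} and has normal velocity $\phi$. This gives the weighted form of Huisken's formula,
\begin{equation}\label{evol}
\int_{M_b}g-\int_{M_a}g=\int_a^b\!\int_{M_\tau}\big(Dg\cdot\phi-g|\phi|^2\big)\,d\tau ,
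\end{equation}
for $g\in C^1_c(\R^{n+1})$. Take $g=\zeta^2$, where $\zeta$ is a cutoff of $(1+|x|^2)^j$, and use $2\zeta D\zeta\cdot\phi\le\frac12\zeta^2|\phi|^2+2|D\zeta|^2$. Removing the cutoff shows that $\int_{M_\tau}(1+|x|^2)^{2j}|\phi|^2$ is locally integrable in $\tau$. So almost every $M_\tau$ is admissible, and \eqref{evol} extends to all polynomials $g$ by dominated convergence.

We say that $M_i$ converges \emph{smoothly} to a cylinder if, in each fixed ball, $M_i$ is eventually a multiplicity one normal graph over the cylinder, and the graph functions tend to zero in $C^\infty_{\rm loc}$. We assume the following two standard theorems.

\begin{itemize}
\item[(A)] \emph{Compactness} (\cite{Hu}, \cite[Lemma~8]{Il}). Every sequence $\tau_i\to\infty$ has a subsequence along which, for every $s\in\R$, $M_{\tau_i+s}$ converges as measures to a shrinker $\Sigma$ independent of $s$. The tangent flows at $(0,0)$ are the flows $\sqrt{-t}\,\Sigma$ so obtained.
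\item[(B)] \emph{Local regularity.} If $\Sigma$ in (A) is a cylinder, then $M_{\tau_i}\to\Sigma$ smoothly (\cite{Br,Wh}; see \cite[Lemma~2.1]{Sc}). If shrinkers converge as measures to a cylinder, then they converge smoothly \cite{Al}.
\end{itemize}

Write points of $\Cyl$ as $(z,y)\in\R^{k+1}\times\R^{n-k}$. The Jacobi operator of $\Cyl$ is $L=\Delta-\frac12x\cdot\nabla+1$. Its kernel is well known.

\begin{lemma}\label{jacobi}
If $Lu=0$ and $\int_\Cyl(u^2+|\nabla u|^2)<\infty$, then
\[
u=y\cdot Ay-2\tr A+y\cdot Bz
\]
for a symmetric matrix $A$ and a linear map $B:\R^{k+1}\to\R^{n-k}$.
\end{lemma}

\begin{proof}
The weighted $L^2$ space has an orthogonal basis of products of a spherical harmonic of degree $\ell$ and a Hermite polynomial in $y$ of degree $j$. Such a product is an eigenfunction of $L$ with eigenvalue $1-\frac{\ell(\ell+k-1)}{2k}-\frac j2$. This vanishes only for $(\ell,j)=(0,2)$ and $(1,1)$. Integration by parts shows that $u$ is orthogonal to all the other basis elements.
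\end{proof}

We now define the axis. Let
\[
S(M)=\int_Mx\otimes x .
\]
With $F=\int_\Cyl1$, the matrix $S(\Cyl)$ has eigenvalue $2F$ on $\R^{n-k}$ and eigenvalue $\frac{2k}{k+1}F$ on $\R^{k+1}$. Fix numbers $\frac{2k}{k+1}F<\beta_1<\beta_2<2F$. We say that $M$ \emph{has an axis} if $n-k$ eigenvalues of $S(M)$ are greater than $\beta_2$ and the others are less than $\beta_1$. In that case $P(M)$ denotes the orthogonal projection onto the span of the eigenvectors with eigenvalue greater than $\beta_2$. Every $M$ that satisfies \eqref{area} and is weakly close to a cylinder has an axis. A cylinder is determined by its projection $P$.

\begin{lemma}\label{proj}
If $M$ and $M'$ have axes, then the corresponding matrices satisfy
\[
|P'-P|\le C\,|(I-P')(S'-S)P| .
\]
\end{lemma}

\begin{proof}
If $Se=\lambda e$ with $\lambda>\beta_2$, and $S'e'=\lambda'e'$ with $\lambda'<\beta_1$, then $e'\cdot(S'-S)e=(\lambda'-\lambda)\,e'\cdot e$. Squaring and summing over orthonormal eigenvectors gives
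\[
(\beta_2-\beta_1)\,|(I-P')P|\le|(I-P')(S'-S)P| .
\]
Since $P$ and $P'$ have the same rank, $|P'-P|^2=2|(I-P')P|^2$.
\end{proof}

\section{Non-concentration}\label{sec:nonconc}

Let $M$ be admissible and have an axis. We show that its distance to the corresponding cylinder is controlled by $\phi$ and by the part of $M$ in a fixed ball. With $P=P(M)$, set
\[
y=Px,\qquad z=x-y,\qquad \nu_y=P\nu,\qquad \nu_z=\nu-\nu_y,
\]
\[
f=|x|^2-2n,\qquad w=|z|^2-2k,\qquad \omega=(1+|x|^2)^{3/2}.
\]
The cylinder with the same axis as $M$ is $\{w=0\}$. Since $\operatorname{div}_Mx=n$ and $\operatorname{div}_Mz=k+1-|\nu_z|^2=k+|\nu_y|^2$, we have
\begin{equation}\label{divs}
\dv x=-\tfrac12f,\qquad \dv z=|\nu_y|^2-\tfrac12w .
\end{equation}

Fix a smooth nondecreasing function $\psi$ with $\psi(s)=s$ for $|s|\le1$ and $\psi'(s)=0$ for $|s|\ge2$. Define
\[
v=\psi(w),\qquad h=(v^2+|\nabla v|^2)^{1/2},\qquad q=\dv(Dv)+v,
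\]
\[
E(M)=\int_M\omega h^2,\qquad \Phi(M)=\int_M\omega|\phi|^2 .
\]
The function $v$ depends only on $z$ and is constant for large $|z|$. So $v$, $Dv$, $h$ and $q$ are bounded by $C$. Moreover,
\begin{equation}\label{pointwise}
|\nu_y|\le h,\qquad |q|\le Ch^2,\qquad |w|\le C(1+|x|^2)\,h .
\end{equation}
Where $|w|\ge1$, these bounds hold because $h\ge1$. Where $|w|<1$, we have $v=w$, so $q=2|\nu_y|^2$ by \eqref{divs}. There $|z|^2>2k-1\ge1$, and the bounds follow from
\[
\tfrac14|\nabla v|^2=|z|^2-(z\cdot\nu_z)^2\ge|z|^2|\nu_y|^2\ge|\nu_y|^2 .
\]
Finally, \eqref{fv} with $X=\xi Dv$ gives a weak equation for $v$ on all of $M$:
\begin{equation}\label{weak}
\int_M(\nabla\xi\cdot\nabla v-\xi v)=-\int_M\xi\,(q+\phi\cdot Dv).
\end{equation}

\begin{lemma}\label{nonconc}
There is a radius $R_0=R_0(n)$ such that
\[
E\le C\int_{M\cap B_{R_0}}v^2+C\Phi .
\]
\end{lemma}

\begin{proof}
Take $\xi=\omega v$ in \eqref{weak}. Since $|D\omega|\le3\omega$ and $|q|\le Ch$, we get $E\le C\int_M\omega|v|(h+|\phi|)$. By Young's inequality,
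\begin{equation}\label{cacc}
E\le C\int_M\omega v^2+C\Phi .
\end{equation}
Next take $X=\omega v^2x$ in \eqref{fv}. Using \eqref{divs} and the boundedness of $v$, we find
\[
\frac12\int_Mf\omega v^2=\int_M\big(x\cdot\nabla(\omega v^2)+\omega v^2\,x\cdot\phi\big)
\le C\int_M\omega\,|x|\,|v|\,(h+|\phi|).
\]
As $f=|x|^2-2n$, Young's inequality gives $\int_M|x|^2\omega v^2\le C(E+\Phi)$. Hence for every $R>0$,
\[
\int_M\omega v^2\le(1+R^2)^{3/2}\int_{M\cap B_R}v^2+CR^{-2}(E+\Phi).
\]
Insert this in \eqref{cacc}, and take $R=R_0$ large enough to absorb the term in $E$.
\end{proof}

\section{The moment estimates}\label{sec:moments}

When \eqref{evol} is applied to $f^2$ and to $x\otimes x$, the terms linear in $\phi$ are
\[
\int_MD(f^2)\cdot\phi\qquad\text{and}\qquad N(M)=\int_M(\phi\otimes x+x\otimes\phi).
\]
We first relate them to the tilt $\nu_y$.

\begin{lemma}\label{moments}
If $M$ is admissible and has an axis, then
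\begin{gather}
\int_MD(f^2)\cdot\phi\le-4\int_Mf|\nu_y|^2+C\sqrt{E\Phi},\label{fourth}\\
|(I-P)NP|=2\,\Big|\int_M\nu_z\otimes\nu_y\Big|\le C\sqrt{E\Phi}.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
We have $\nabla f\cdot z=2x^T\cdot z^T=\nabla w\cdot x$. Together with \eqref{divs}, this gives the pointwise identity
\begin{equation}\label{key}
\dv(fz-wx)=f|\nu_y|^2 .
\end{equation}
Since $D(f^2)=4fx=4(fz-wx)+4(fy+wx)$, it follows from \eqref{fv} that
\[
\int_MD(f^2)\cdot\phi=-4\int_Mf|\nu_y|^2+4\int_M(fy+wx)\cdot\phi .
\]
As $\phi$ is normal, $|P\phi|=|\nu_y||\phi|$. So $|(fy+wx)\cdot\phi|\le C\omega h|\phi|$ by \eqref{pointwise}, and \eqref{fourth} follows from the Cauchy--Schwarz inequality.

Now let $e$, $e'$ be unit vectors with $Pe=e$ and $Pe'=0$. The two fields $X=(x\cdot e')e$ and $X=(x\cdot e)e'$ both satisfy
\[
\dv X=-(\nu\cdot e')(\nu\cdot e)-\tfrac12(x\cdot e')(x\cdot e).
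\]
The last term integrates to $-\frac12e'\cdot Se$, which is zero by the definition of $P$. Thus \eqref{fv} gives
\[
\int_M(x\cdot e')(\phi\cdot e)=\int_M(\phi\cdot e')(x\cdot e)=\int_M(\nu\cdot e')(\nu\cdot e).
\]
The first two integrals add up to $e'\cdot Ne$, and the first is bounded in absolute value by $\int_M|x|h|\phi|\le\sqrt{E\Phi}$. This proves \eqref{second}.
\end{proof}

The next proposition is the main estimate. Although $f$ changes sign, the integral $\int_Mf|\nu_y|^2$ is comparable to $E$ when $M$ is near a cylinder and $\Phi$ is much smaller than $E$.

\begin{prop}\label{coercive}
Let $M_i$ be admissible and converge smoothly to a cylinder. Then there is $K>0$ such that, for all large $i$, $M=M_i$ satisfies
\begin{equation}\label{mainest}
\int_MD(f^2)\cdot\phi\le K\Phi(M)-K^{-1}E(M).
\end{equation}
\end{prop}

\begin{proof}
For large $i$, $M_i$ has an axis, and $P(M_i)$ converges to the projection of the limit by Lemma~\ref{proj}. Both sides of \eqref{mainest} are invariant under rotations. After rotating each $M_i$, we may therefore assume that $M_i\to\Cyl$ and $P(M_i)=P(\Cyl)$. Write $E_i=E(M_i)$ and $\Phi_i=\Phi(M_i)$.

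Suppose the proposition is false. After passing to a subsequence, \eqref{mainest} fails for $M_i$ with $K=i$. By \eqref{fourth} and Young's inequality,
\[
4\int_{M_i}f|\nu_y|^2+\frac i2\,\Phi_i<\frac Ci\,E_i .
\]
The integral is at least $-2nE_i$ by \eqref{pointwise}. Hence $E_i>0$, and
\begin{equation}\label{contra}
\frac{\Phi_i}{E_i}\to0,\qquad \limsup_{i\to\infty}\frac1{E_i}\int_{M_i}f|\nu_y|^2\le0 .
\end{equation}
Lemma~\ref{nonconc} now gives, for large $i$,
\begin{equation}\label{mass}
E_i\le C\int_{M_i\cap B_{R_0}}v^2 .
\end{equation}
In particular $E_i\to0$ and $\Phi_i\to0$.

\emph{Step 1: a nonzero Jacobi field.} Using the graph parametrizations, regard $u_i=E_i^{-1/2}v|_{M_i}$ as functions on domains exhausting $\Cyl$. They are bounded in $H^1_{\rm loc}$, and by \eqref{weak},
\[
\Delta_{M_i}u_i-\tfrac12x\cdot\nabla u_i+u_i=E_i^{-1/2}(q+\phi\cdot Dv).
\]
The right side tends to zero in $L^2_{\rm loc}$. Indeed, $|q|\le Ch^2$, where $h\to0$ locally uniformly and $E_i^{-1/2}h$ is bounded in $L^2_{\rm loc}$; and $\Phi_i/E_i\to0$. The coefficients on the left converge smoothly to those of $L$. By interior $H^2$ estimates and Rellich's theorem, a subsequence of $u_i$ converges strongly in $H^1_{\rm loc}$ to a solution of $Lu=0$. Fatou's lemma gives $\int_\Cyl(u^2+|\nabla u|^2)\le1$, and \eqref{mass} gives $u\ne0$. So $u$ is as in Lemma~\ref{jacobi}, with $(A,B)\neq(0,0)$.

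Orient the graphs outward, so that $\nu\to z/\sqrt{2k}$ locally uniformly. Where $|w|<1$ we have $\nabla v=2z-2(z\cdot\nu)\nu$, and so $P\nabla v=-2(z\cdot\nu)\nu_y$. Therefore
\begin{equation}\label{tilt}
E_i^{-1/2}\nu_y\longrightarrow-\frac{P\nabla u}{\sqrt{8k}}=-\frac{2Ay+Bz}{\sqrt{8k}}\qquad\text{in }L^2_{\rm loc}.
\end{equation}

\emph{Step 2: $B=0$.} By \eqref{second},
\[
\Big|\int_{M_i}\nu_z\otimes E_i^{-1/2}\nu_y\Big|\le C\sqrt{\Phi_i}\to0 .
\]
Since $\int_{M_i}|\nu_y|^2\le E_i$, the part of this integral outside $B_R$ has norm at most $(\int_{M_i\setminus B_R}1)^{1/2}$. This is small for large $R$, uniformly in $i$. So we may pass to the limit using \eqref{tilt}, and we obtain $\int_\Cyl z\otimes(2Ay+Bz)=0$. Now $\int_\Cyl z\otimes y=0$, while $\int_\Cyl z\otimes z$ is a positive multiple of the identity of $\R^{k+1}$. Hence $B=0$.

\emph{Step 3: $A=0$.} Since $f\ge0$ outside $B_{\sqrt{2n}}$, \eqref{contra} and \eqref{tilt} give $\int_{\Cyl\cap B_R}f|Ay|^2\le0$ for every $R>\sqrt{2n}$. Thus $\int_\Cyl f|Ay|^2\le0$. On the other hand, \eqref{fv} on $\Cyl$ with $X=|Ay|^2x$ says that
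\[
\int_\Cyl f|Ay|^2=2\int_\Cyl x\cdot\nabla|Ay|^2=4\int_\Cyl|Ay|^2 .
\]
Hence $A=0$. This contradicts $(A,B)\ne(0,0)$.
\end{proof}

\section{The main argument}\label{sec:main}

The case $\phi=0$ of Proposition~\ref{coercive} gives the rigidity theorem of \cite{CIM}.

\begin{prop}\label{rigid}
If shrinkers $\Sigma_i$ converge as measures to a cylinder, then $\Sigma_i$ is a cylinder for all large $i$.
\end{prop}

\begin{proof}
The convergence is smooth by (B), so \eqref{mainest} gives $E(\Sigma_i)=0$ for large $i$. Thus $\Sigma_i$ is supported in the cylinder $\{w=0\}$. Since $H$ is normal, $\int\operatorname{div}_{\Sigma_i}X\,d\mu_{\Sigma_i}=0$ for every compactly supported $X$ tangent to this cylinder. The cylinder is connected, so the multiplicity of $\Sigma_i$ is constant on it. By smooth convergence, the constant is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: every limit is a cylinder.} The Radon measures satisfying \eqref{area} form a compact metrizable space in the weak topology, and $\tau\mapsto\mu_{M_\tau}$ is a continuous path in it. So the set $\Omega$ of its limit points as $\tau\to\infty$ is connected. By (A), $\Omega$ consists of shrinkers. The cylinders in $\Omega$ form a closed subset, which contains $\Cyl$ and is open by Proposition~\ref{rigid}. So $\Omega$ consists of cylinders. By (B), every sequence $\tau_i\to\infty$ has a subsequence along which $M_{\tau_i}$ converges smoothly to a cylinder.

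\emph{Step 2: the fourth moment decreases.} By Step 1, $M_\tau$ has an axis for all large $\tau$. There are $K$ and $\tau_0$ such that \eqref{mainest} holds for every admissible $M_\tau$ with $\tau\ge\tau_0$. Otherwise it would fail with $K=i$ at some times $\tau_i\to\infty$, contrary to Step 1 and Proposition~\ref{coercive}.

Since $f^2$ grows like $|x|^4$ and $\omega$ like $|x|^3$, we can choose a constant $\kappa$ with
\[
G:=f^2+\kappa\ge(K+1)\,\omega\qquad\text{on }\R^{n+1}.
\]
Then \eqref{evol} and \eqref{mainest} give, for $\tau_0\le a<b$,
\begin{equation}\label{monotone}
\int_{M_b}G-\int_{M_a}G\le-\int_a^b\big(K^{-1}E+\Phi\big)\,d\tau .
\end{equation}
As $G>0$, we conclude that
\begin{equation}\label{finite}
\int_{\tau_0}^\infty(E+\Phi)\,d\tau<\infty .
\end{equation}

\emph{Step 3: the axis converges.} Write $S(\tau)$, $P(\tau)$, $N(\tau)$ for the matrices of $M_\tau$. By \eqref{evol}, $S$ is locally absolutely continuous, with
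\[
\frac{dS}{d\tau}=N-\int_{M_\tau}|\phi|^2\,x\otimes x .
\]
By Lemma~\ref{proj}, $P$ is locally absolutely continuous too. The same lemma and \eqref{second} give, for almost every $\tau\ge\tau_0$,
\[
\Big|\frac{dP}{d\tau}\Big|\le C\,\Big|(I-P)\frac{dS}{d\tau}P\Big|\le C\big(\sqrt{E\Phi}+\Phi\big)\le C(E+\Phi).
\]
By \eqref{finite}, $P(\tau)$ converges as $\tau\to\infty$. Hence all cylinders in $\Omega$ have the same axis, and $\Omega=\{\Cyl\}$. By (A), this proves the theorem.
\end{proof}

\section{Appendix}

We record two extensions, neither of which is used above.

\subsection{Flows without a global area bound}
Let the flow be smooth and properly immersed, with no assumption at spatial infinity. Fix a smooth function $0\le\chi\le1$ that is supported in $B_2$ and equals $1$ on $B_1$. The local monotonicity formula \cite[Chapter~4]{Ec2} bounds the area ratios of $M_t\cap B_2$ uniformly for $t$ near $0$. So (A) and (B) still hold, and \eqref{area} holds for the measures $\chi_\tau\mu_{M_\tau}$, where $\chi_\tau(x)=\chi(e^{-\tau/2}x)$. Use these measures in all integrals over $M_\tau$. Formula \eqref{fv} and the time integrand in \eqref{evol} then acquire the errors
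\[
-\int X\cdot\nabla\chi_\tau\,\rho\,d\mu_{M_\tau}
\qquad\text{and}\qquad
\int\big(g\,\partial_\tau\chi_\tau-\dv(gD\chi_\tau)\big)\rho\,d\mu_{M_\tau}.
\]
The integrands are supported in $\{e^{\tau/2}\le|x|\le2e^{\tau/2}\}$. So the errors are $O(e^{-\tau})$ for each $X$ and $g$ used above, uniformly in $P$, and the local equation for $u_i$ is unchanged.

Replace $\Phi$ by $\Phi+e^{-\tau}$, and let constants depend on $\Lambda$. Then Lemma~\ref{nonconc} holds as stated, and the relations \eqref{fourth} and \eqref{second} hold up to an error $C\Phi$. In Proposition~\ref{coercive} this error is absorbed by $\frac i2\Phi_i$, and in Step 2 of that proof it contributes $C\Phi_i/\sqrt{E_i}\to0$. In the proof of Theorem~\ref{main}, the integrand in \eqref{monotone} and the formula for $dS/d\tau$ gain integrable terms $O(e^{-\tau})$. The conclusion follows as before.

\subsection{Brakke flows}
Theorem~\ref{main} also holds for integral Brakke flows satisfying \eqref{area}. For these, (A) and (B) remain valid \cite{Il,Br,To}, and \eqref{evol} holds with ``$\le$'' for $g\ge0$. This is enough for the admissibility of almost every slice and for Step 2 of the proof of the theorem. The other two steps change as follows.

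In Step 1 the path may jump. However, for $0\le g\in C_c^2$ we have $Dg\cdot\phi-g|\phi|^2\le\sup_{g>0}|Dg|^2/(4g)<\infty$. So $\int_{M_\tau}g-C_g\tau$ is nonincreasing for some constant $C_g$. Monotone functions that converge pointwise to a continuous function converge locally uniformly, so the convergence in (A) is locally uniform in $s$. Thus the diameter of $\{\mu_{M_{\tau+s}}:0\le s\le1\}$ tends to zero as $\tau\to\infty$, and $\Omega$ is still connected.

For Step 3, put $J(\tau)=\int_{\tau_0}^\tau N(s)\,ds-S(\tau)$. Taking $g=(x\cdot e)^2$ in \eqref{evol} shows that $J$ is nondecreasing as a quadratic form. Taking $g=G-|x|^2\ge K\omega$ and using \eqref{mainest} gives
\[
\tr J(\tau)\le\int_{\tau_0}^\tau\tr N(s)\,ds\le\int_{M_{\tau_0}}G .
\]
So $\tr J$ has a finite limit. By Lemma~\ref{proj}, for $\tau_0\le a<b$,
\[
|P(b)-P(a)|\le C\int_a^b\big|(I-P(b))N(\tau)P(a)\big|\,d\tau+C\tr\big(J(b)-J(a)\big).
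\]
Apply this on each interval of a partition of $[a,b]$, add, and let the mesh tend to zero. The function $J$, and hence $S$ and $P$, is continuous off a countable set. So dominated convergence and \eqref{second} give
\[
|P(b)-P(a)|\le C\int_a^b\sqrt{E\Phi}\,d\tau+C\tr\big(J(b)-J(a)\big).
\]
The right side tends to zero as $a,b\to\infty$, so $P(\tau)$ converges.

\end{document}
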